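# Polynomial bounds in the uniform Bogomolov and Mordell–Lang theorems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a subvariety of a polarized abelian variety of dimension $g$ in characteristic zero. We prove that the points of $X$ in a group of rank $r$ are covered by $(2\deg X)^{\kappa(r+1)}$ cosets contained in $X$, where $\kappa$ is effective and depends only on $g$. The main step is a lower bound for the essential minimum of $X$ that is linear in the Faltings height and inverse polynomial in the degree. We also prove, for every abelian variety over $\overline{\mathbb Q}$, a Bogomolov bound that is optimal up to a logarithmic factor. This bound was previously known only under a conjecture on ordinary primes.

## 1. Introduction

Let $A$ be an abelian variety of dimension $g\ge1$ over $\overline{\mathbb Q}$, with a symmetric ample line bundle $L$ and Néron–Tate height $\hat h$. We give $A(\overline{\mathbb Q})\otimes\mathbb R$ the norm $|x|=\hat h(x)^{1/2}$. Put $h(A)=\max\{1,h_F(A)\}$, where $h_F$ is the stable Faltings height.

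Subvarieties are closed and irreducible, and degrees are taken with respect to $L$. The degree of a closed set is the sum of the degrees of its components. The *essential minimum* $\mu(X)$ is the infimum of the $t$ for which $\{x\in X:\hat h(x)\le t\}$ is Zariski dense. We write $\langle X\rangle$ for the abelian subvariety generated by $X-X$, and say that $X$ *generates* $A$ if $\langle X\rangle=A$. A *coset* is a translate of an abelian subvariety.

### Results

For each $g$ there is an effectively computable $\kappa=\kappa(g)$ for which the following four statements hold. We write $\Delta=2\deg X$.

**Theorem 1.** *If $X$ generates $A$ and has finite stabilizer, then*
$$\mu(X)\ \ge\ \Delta^{-\kappa}\,h(A).\tag{1}$$
*Moreover, the points of $X$ of height at most $\Delta^{-\kappa}h(A)$ lie in a proper closed subset of degree at most $\Delta^\kappa$.*

**Theorem 2.** *Let $X\subset A$ be any subvariety and $V\subset A(\overline{\mathbb Q})\otimes\mathbb R$ a subspace of dimension $r$. Then*
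$$\{x\in X(\overline{\mathbb Q}):\operatorname{dist}(x,V)\le\Delta^{-\kappa}\}$$
*is covered by at most $\Delta^{\kappa(r+1)}$ cosets contained in $X$.*

**Corollary 3.** *Let $X$ be a subvariety of a polarized abelian variety of dimension $g$ over an algebraically closed field of characteristic zero. If $\Gamma$ is a subgroup of rank $r$, then $X\cap\Gamma$ is covered by at most $\Delta^{\kappa(r+1)}$ cosets contained in $X$.*

**Theorem 4.** *Suppose that $X\ne A$ generates $A$. Let $\omega$ be the least degree of a hypersurface of $A$ containing $X$. Let $N_0\ge1$ be an integer such that $A$ has potentially good reduction at all finite places not dividing $N_0$. Then*
$$\mu(X)\ \ge\ \frac{\deg A}{\omega}\,\bigl(2+h(A)+\log(N_0\,\omega\deg A)\bigr)^{-\kappa}.$$

The components of $[n]^{-1}X$ show that a power of the degree is needed in Theorem 1, and that the exponent of $\omega$ in Theorem 4 is optimal. I have not computed $\kappa$, and Theorems 1 and 2 do not give the optimal exponents.

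### Previous results

The qualitative statements are due to Faltings, Raynaud and Hindry (Mordell–Lang), Ullmo and Zhang (Bogomolov), and Poonen and Zhang (their combination). Moriwaki extended the last two to finitely generated fields [Mo, Theorems II and III]. His Gram determinant $\delta(\gamma_1,\dots,\gamma_r,x)$ equals $\delta(\gamma_1,\dots,\gamma_r)\operatorname{dist}(x,V)^2$, where $V$ is the span of the $\gamma_i$. So Theorem 2 is a quantitative form of his Theorem II over $\overline{\mathbb Q}$.

The known quantitative results are as follows.

* **Polynomial but not uniform.** David and Philippon [DP02] proved a lower bound for $\mu(X)$ that is inverse polynomial in $\deg X$ but decreases with $h(A)$. Rémond [R2] deduced a version of Corollary 3 with a constant depending on $A$.
* **Uniform but not explicit.** Gao, Ge and Kühne [GGK] proved Theorem 1 and Corollary 3 with unspecified constants $c(g,\deg X)$, following work of Dimitrov–Gao–Habegger and Kühne on curves. They ask whether explicit bounds can be obtained. Lin, Lu and Yap [LLY] recently gave another proof of the height gap, in all characteristics, using ultraproducts. Semiabelian versions are in [Hu, HLY].
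* **Special cases.** Explicit uniform bounds are known for powers of an elliptic curve [DP07] and for curves in their Jacobians [YYZ].
* **Optimal up to logarithms.** Amoroso and David [AD] proved the analogue of Theorem 4 for tori. Galateau [Ga] proved $\mu(X)\ge c(A,L)\,\omega^{-1}(\log 3\deg X)^{-\lambda}$ assuming that $A$ has a positive density of ordinary primes.

Thus Theorems 1 and 2 and Corollary 3 give bounds that are uniform, effective and polynomial at once. Theorem 4 removes Galateau's hypothesis.

### Method

As in [LLY], we treat divisors first and then reduce to them, using the sum maps of Xie–Yuan [XY] and contracted divisors. Both steps need different arguments to give polynomial bounds.

For divisors (§4), a heat-kernel estimate treats all places simultaneously and replaces the compactness argument. In the reduction (§5), we find the contracted divisor in a twofold fibre product rather than in a Galois closure, so degrees stay polynomial.

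Theorem 4 (§7) follows the strategy of Dobrowolski, Amoroso–David and Amoroso–Viada [AV]. Its $p$-adic input is that $[p]$ factors through Frobenius modulo $p$, which holds for ordinary and non-ordinary reduction alike.

## 2. Preliminaries

All constants implied by $O(\cdot)$ and $\ll$ are effective and depend only on $g$. Auxiliary abelian varieties have dimension $O(1)$, and powers of $A$ carry the product polarization. Line bundles are written additively, and $\equiv$ denotes numerical equivalence.

### Degrees

**(D1)** The intersection of any nonempty family of closed sets of degree at most $D$ has degree at most $(2D)^{O(1)}$. Indeed, in the embedding by $3L$ each set is cut out by forms of degree $\ll D$, and Bézout's inequality applies. This covers $\operatorname{Stab}Y=\bigcap_{y\in Y}(Y-y)$.

**(D2)** Let $f:(A,L)\to(A',L')$ be a homomorphism with $cL-f^*L'$ nef, where $c\ge1$. Then $\deg f(Y)\le c^{\dim Y}\deg Y$ and $\mu(f(Y))\le c\,\mu(Y)$. We call $f$ *bounded* if $c=O(1)$. Sums, differences and projections between powers of $A$ are bounded.

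**(D3)** If $0\in Y$, the sums $Y+\dots+Y$ increase strictly in dimension until they equal $\langle Y\rangle$. Hence $\deg\langle Y\rangle\le(2\deg Y)^{O(1)}$.

**(D4)** There is an isogeny $\varphi$ of degree $h^0(L)=\deg A/g!$ onto a principally polarized $(A',\Theta)$, with $\Theta$ symmetric and $\varphi^*\Theta\equiv L$. For an effective divisor $E$, the class $g\frac{\deg E}{\deg A}L-E$ is nef. This is because the eigenvalues of $E$ relative to $L$ are nonnegative with sum $g\deg E/\deg A$.

**(D5)** For an abelian subvariety $B$, put $e_B=h^0(L|_B)^2$. Then $e_B$ times the orthogonal projection onto $B$ is an endomorphism $\pi_B$ of $A$, and the complement $B^\perp$ is the image of $e_B-\pi_B$. So if $A$ and $B$ have degree at most $D$, then $\deg B^\perp$ and $\#(B\cap B^\perp)$ are at most $(2D)^{O(1)}$.

The Faltings height is additive, is at least $-O(1)$ (Bost), and changes by at most $\frac12\log n$ under an isogeny of degree $n$. Hence, if $A,B,B_1,B_2$ have degree at most $D$,
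$$h(B)\le h(A)+O(\log 2D),\qquad h(B_1+B_2)\le h(B_1)+h(B_2)+O(\log2D).$$

**Lemma 2.1.** *Over any algebraically closed field of characteristic zero, the maximal cosets in $X$ are translates of at most $\Delta^{O(1)}$ abelian subvarieties, each of degree at most $\Delta^{O(1)}$. If $\operatorname{Stab}X$ is finite, the union $Z$ of the positive-dimensional cosets in $X$ is a proper closed subset of degree at most $\Delta^{O(1)}$.*

*Proof* (after Bogomolov and Rémond). Let $x+B$ be a maximal coset, and let $Y$ be a component of $Z_B=\bigcap_{b\in B}(X-b)$ through $x$. Then $B\subset\operatorname{Stab}^0Y$ and $x+\operatorname{Stab}^0Y\subset X$. So $B=\operatorname{Stab}^0Y$, and (D1) bounds its degree.

To count such $B$, we may assume by (D4) that $L$ is principal. The Rosati form is then integral and positive definite on the lattice $\operatorname{End}A$, which has rank at most $4g^2$. The element $\pi_B$ determines $B$ and has norm at most $\Delta^{O(1)}$, so a packing argument gives the count.

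Finally, $Z$ is the union of the corresponding $Z_B$ with $B\neq0$, and each of these is proper in $X$ when $\operatorname{Stab}X$ is finite. ∎

### Arithmetic intersections

We work over a sufficiently large number field $K$. Absolute values extend the usual ones of $\mathbb Q$ and have weights $w_v=[K_v:\mathbb Q_v]/[K:\mathbb Q]$.

Symmetric nef line bundles on abelian varieties carry their canonical adelic metrics, which are nef. Nef adelic line bundles have nonnegative intersection numbers on effective cycles. We write $[b]$ for the trivial bundle with a constant metric of height $b$. A *small section* is a nonzero section of norm at most $1$ everywhere.

We use the following results, in which $Y$ is projective of dimension $n$.

**(A1)** (Zhang [Z].) If $N$ is ample and $\bar N$ is semipositive, the essential minimum of $h_{\bar N}$ on $Y$ is at least $\bar N^{n+1}/((n+1)N^n)$. For $Y\subset A$, the number $\hat h(Y)=\bar L^{n+1}\cdot Y/((n+1)\deg Y)$ satisfies
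$$\hat h(Y)\le\mu(Y)\le(n+1)\hat h(Y).$$

**(A2)** (Chambert-Loir–Thuillier [CT].) For integrable $\bar N,\bar N_1,\dots,\bar N_n$ and a nonzero section $s$ of $N$ on $Y$,
$$\bar N_1\cdots\bar N_n\cdot\operatorname{div}s=\bar N_1\cdots\bar N_n\bar N+\sum_vw_v\int\log\|s\|_v\,c_1(\bar N_1)\cdots c_1(\bar N_n).$$
We put $h_{\sup}(s)=\sum_vw_v\log\sup\|s\|_v$. When all $\bar N_i$ equal $\bar L$, the last sum is at most $h_{\sup}(s)\deg Y$.

**(A3)** (Yuan [Y]; see [YZ, §5.2].) If $\bar P,\bar N$ are nef and $\bar P^{n+1}>(n+1)\bar P^n\bar N$, then a positive multiple of $\bar P-\bar N$ has a small section.

**(A4)** ([YZ, Chapter 4].) Let $f:Y\to W$ be flat of relative dimension $r$, with $W$ normal and projective, and let $\bar N$ be nef. The Deligne pairing $\bar M=\langle\bar N,\dots,\bar N\rangle$ is nef on $W$ and satisfies the projection formula. Moreover $h_{\bar M}(z)=\bar N^{r+1}\cdot[f^{-1}(z)]$.

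## 3. Fibres and contracted divisors

**Lemma 3.1.** *Let $\bar P,\bar N$ be nef on a projective variety of dimension $e\ge1$, with $P^e>0$. Let $a\geq1$ be an integer and $b$ a real number such that*
$$aP^e\ge2e\,P^{e-1}N,\qquad bP^e>2\bar P^e\bar N.$$
*Then a positive multiple of $a\bar P+[b]-\bar N$ has a small section.*

*Proof.* Put $\bar P'=a\bar P+[b]$. Expanding, and using $\bar P^{e+1}\ge0$,
$$\bar P'^{\,e+1}-(e+1)\bar P'^{\,e}\bar N\ \ge\ (e+1)a^e\Bigl(bP^e-\bar P^e\bar N-\frac{eb}{a}P^{e-1}N\Bigr)>0 .$$
Apply (A3). ∎

In the next two lemmas, $f:A\to A'$ is a bounded homomorphism, $Y\subset A$ is a subvariety, and $\varepsilon>\mu(Y)$. We put $e=\dim f(Y)$ and $r=\dim Y-e$, and write $\bar P$ for the pullbacks of $\bar L'$.

**Lemma 3.2.** *There is a dense open set $U\subset f(Y)$ such that, for $z\in U(\overline{\mathbb Q})$, every component $F$ of $Y\cap f^{-1}(z)$ has dimension $r$ and satisfies*
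$$\deg F\ll\deg Y,\qquad\mu(F)\ll(\hat h(z)+\varepsilon)\deg Y .$$

*Proof.* We may assume $e\ge1$. The bound for $\deg F$ follows from $L^rP^e\cdot Y\ll\deg Y$.

By flattening, choose a normal projective birational model $W\to f(Y)$ over which the strict transform of $Y$ is flat. Let $\bar M$ be the Deligne pairing of $r+1$ copies of $\bar L$. On $W$ we have $P^e\ge1$ and, by (A1),
$$P^{e-1}M=P^{e-1}L^{r+1}\cdot Y\ll\deg Y,\qquad \bar P^e\bar M=\bar P^e\bar L^{r+1}\cdot Y\ll\varepsilon\deg Y .$$
Lemma 3.1 gives $h_{\bar M}(z)\ll(\hat h(z)+\varepsilon)\deg Y$ outside the divisor of a small section. Finally, $\mu(F)\le\bar L^{r+1}\cdot F\le h_{\bar M}(z)$ by (A1) and (A4). ∎

**Lemma 3.3.** *Let $R\subset Y$ be a subvariety of codimension one with $\dim f(R)\le e-2$. Put $\Lambda=2\deg Y\deg R$. Then $\mu(R)\le\Lambda^{O(1)}\varepsilon$.*

*Proof.* *Step 1: a section with poles only along $R$.* Embed $A$ by $3L$. Choose a form $F$ of degree $\ll\deg R$ that vanishes on $R$ but not on $Y$. Choose a nonconstant form $G$ of degree at most $\Lambda^{O(1)}$ that vanishes on the other components of $Y\cap\{F=0\}$ but not on $R$.

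The orders of vanishing of $F$ on the normalization of $Y$ are at most $\Lambda^{O(1)}$. So, after replacing $G$ by a suitable power, $\rho=G/F$ is a rational section of $cL$ with $1\le c\le\Lambda^{O(1)}$, and it is regular on the normalization of $Y\setminus R$.

*Step 2: cutting down.* Let $R_0\subsetneq R$ be any closed set containing $R\cap\{G=0\}$. Fix a basis $(s_i)$ of $H^0(A,3L)$. For roots of unity $\zeta_i$, consider the sections $[n]^*\sum\zeta_is_i$ of $DL$, where $D=3n^2$. Their $h_{\sup}$ is bounded independently of $n$ and the $\zeta_i$.

Fix a large $n$, and cut $Y$ and $R$ by $r$ general such sections. By Bertini's theorem we obtain integral varieties $R_1\subset Y_1$ of dimensions $e-1$ and $e$, with $R_1\not\subset R_0$ and $F|_{Y_1}\neq0$. They satisfy
$$\deg Y_1=D^r\deg Y,\qquad\deg R_1=D^r\deg R,\qquad P^e\cdot Y_1\ge D^r .$$
By (A2), for $n$ large we also have $\bar L^{e+1}\cdot Y_1\ll\varepsilon D^r\deg Y$. So Lemma 3.1 gives a small section $t$ of some $m(a\bar P+[b]-\bar L)$ on $Y_1$, with $a\ll\deg Y$ and $b\ll\varepsilon\deg Y$.

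*Step 3: the order of $t$ along $R_1$.* Let $E_j$ be the prime divisors over $R_1$ on the normalization of $Y_1$. The section $\rho$ is integral over $\mathcal O_{Y_1}$ away from $R_1$, and it has a pole along every $E_j$. Put
$$\alpha=\min_j\frac{\operatorname{ord}_{E_j}t}{\operatorname{ord}_{E_j}(1/\rho)}.$$
Replacing $t$ by a power, we may assume $\alpha\in\mathbb Z$.

Then $t\rho^\alpha$ is a regular section of $maP+(\alpha c-m)L$ that does not vanish identically on some $E_j$. Since $\dim f(R)<\dim E_j$, this $E_j$ is covered by curves contracted by $f$. Restricting to a general such curve gives $\alpha c\ge m$. Therefore $\operatorname{div}t\ge(m/c)R_1$ as cycles.

By (A2),
$$\bar L^e\cdot R_1\le c\,\bar L^e(a\bar P+[b]-\bar L)\cdot Y_1\ll c\,\varepsilon D^r(\deg Y)^2 .$$
So $\mu(R_1)\le\Lambda^{O(1)}\varepsilon$ by (A1). Hence $R\setminus R_0$ contains a point of height at most $\Lambda^{O(1)}\varepsilon$. As $R_0$ was arbitrary, the lemma follows. ∎

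## 4. Ample divisors

Let $M$ be a symmetric ample line bundle on $A$. Let $s\neq0$ be a section, and put $H=\operatorname{div}s$. We take $K$ totally imaginary and such that $A$ has split semistable reduction.

### The local tori

For each place $v$ there are a real torus $T_v\subset A_v^{\rm an}$ and a retraction $\operatorname{tr}_v:A_v^{\rm an}\to T_v$ that is a homomorphism on classical points. For $v\mid\infty$ we take $T_v=A(\mathbb C)$. For finite $v$ we take the canonical skeleton, which is a point if the reduction is good.

Give $T_v$ the flat metric for which the canonical metric of $M$ has weight $|x|^2/2$ on the universal cover. Let $dx$ be the Haar probability measure. Let $\Box$ be the Laplacian if $v$ is finite, and half the Laplacian if $v\mid\infty$. For $\psi\in C^\infty(T_v)$, let $\bar M(\psi)$ be $\bar M$ with its $v$-adic norm multiplied by $e^{-\psi\circ\operatorname{tr}_v}$.

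We use two facts.

**(T1)** If $\|\operatorname{Hess}\psi\|\le1$ and $|t|\le1$, then $\bar M(t\psi)$ is semipositive. Its measure is supported on $T_v$ and equals
$$c_1(\bar M(t\psi))^g=(M^g)\bigl(1+t\,\Box\psi+O(t^2)\bigr)dx .$$

**(T2)** The supremum of $\|s\|_v$ is attained on $T_v$. For finite $v$, the function $\log\|s\|_v$ is continuous on $T_v$.

At infinite places both are immediate. At finite places, a toric metric is semipositive exactly when its weight is convex, and its measure is a constant multiple of the real Monge–Ampère measure of the weight ([GS, Theorems 4.10 and 6.2], [BGJK, §8]). This gives (T1). Statement (T2) follows from the Fourier expansion of theta functions [FRSS]: on the skeleton, the norm of $s$ is the maximum of the norms of its Fourier terms.

Put $u_v=\log\|s\|_v$ on $T_v$, and define
$$I_v=\sup u_v-\int u_v\,dx,\qquad \ell_v=(\operatorname{diam}T_v)^2,\qquad I=\sum_v w_vI_v,\qquad\ell=\sum_v w_v\ell_v .$$
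Since $\bar M^{g+1}=0$, (A2) gives
$$h_{\sup}(s)=g\,\hat h_M(H)+I.\tag{2}$$
Let $\nu_v$ be the image on $T_v$ of the probability measure $c_1(\bar M)^{g-1}\delta_H/(M^g)$.

For a character $\chi$ of $T_v$, write $\Box\chi=-\lambda_\chi\chi$. A nontrivial character takes the value $-1$, so $\ell_v\lambda_\chi\ge1$ for $\chi\ne1$. The characters form a lattice of rank at most $2g$, so packing gives
$$\sum_{\chi\ne1}(\ell_v\lambda_\chi)^je^{-\eta\ell_v\lambda_\chi}\ll\eta^{-g-j}\qquad(0<\eta\le1,\ j=0,1).\tag{3}$$

**Lemma 4.1.** *For $0<\eta\le1$,*
$$I_v\le g\,\ell_v\Bigl(\eta+\sum_{\chi\ne1}e^{-\eta\ell_v\lambda_\chi}|\hat\nu_v(\chi)|\Bigr).$$
*In particular $I\ll\ell$. Moreover $I\ge(1+25\ell)^{-g}$.*

*Proof.* Apply (A2) to $g-1$ copies of $\bar M$ and to $\bar M(\psi)-\bar M$, and use (T1). This gives
$$\int\psi\,d\nu_v=\int\psi\,dx+\frac1g\int u_v\,\Box\psi\,dx .$$
Thus $\Box u_v=g(\nu_v-1)\ge-g$ as distributions. It follows that $e^{t\Box}u_v+gt$ increases with $t$, so $u_v\le e^{t\Box}u_v+gt$. Also $\hat u_v(\chi)=-g\hat\nu_v(\chi)/\lambda_\chi$ for $\chi\neq1$. Taking $t=\eta\ell_v$ gives the first inequality. With $\eta=1$ and (3), it gives $I\ll\ell$.

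Now let $v\mid\infty$ and $x\in H(\mathbb C)$. We can write $\|s\|(x+z)=|F(z)|e^{-|z|^2/2}$ with $F$ entire and $F(0)=0$. By the Schwarz lemma,
$$\|s\|(x+z)\le e^{1/2}|z|\sup\|s\|\qquad(|z|\le1).$$
So $u_v\le\sup u_v-1$ on a ball of radius $1/5$. Shrinking a Voronoi cell shows that this ball has measure at least $(1+25\ell_v)^{-g}$. Sum over $v\mid\infty$ and use convexity. ∎

**Lemma 4.2.** *Let $n=h^0(M)$. Then*
$$\ell\ll n^2(h(A)+\log n),\qquad h_{\sup}(s)\ge\tfrac12h_F(A)-O(\log2n).$$
*If $n=1$, then also $h_{\sup}(s)\ll h(A)$.*

*Proof.* Suppose first that $n=1$. De Jong and Shokrieh [dJS, Theorems A and B] prove
$$\tfrac12h_F(A)=g\,\hat h_M(H)+\sum_vw_vI_v^*+O(1).$$
For finite $v$, their local term is $I_v^*=I_v=\frac12\int\operatorname{dist}(x,0)^2dx$. For $v\mid\infty$, it is defined like $I_v$ with the $L^2$-norm of $s$ in place of the supremum, so $0\le I_v^*\le I_v$. With (2), this gives the lower bound for $h_{\sup}(s)$. It also gives $\hat h_M(H)\ll h(A)$.

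The mean distance to $0$ in $T_v$ is at least half the diameter. So $I_v^*\ge\ell_v/8$ at finite places, and $\sum_{v\nmid\infty}w_v\ell_v\ll h(A)$.

For $v\mid\infty$, let $r_v$ be the length of a shortest nonzero period. Masser's matrix lemma, in the effective form of [Au], states that $\sum_{v\mid\infty}w_vr_v^{-2}\ll h(A)$. The period lattice is isometric to its dual up to a fixed scale, so Mahler's transference theorem gives $\ell_v\ll r_v^{-2}$. Hence $\ell\ll h(A)$. Then $h_{\sup}(s)\ll h(A)$ by (2) and Lemma 4.1.

For general $n$, choose a maximal isotropic subgroup $G$ of the kernel of the polarization. It has order $n$ and lifts to the theta group. The lifted elements multiply the canonical norms by constants and have finite order, so they are isometries.

For some character $\chi$ of $G$, the section $s'=\sum_{\gamma\in G}\chi(\gamma)\gamma s$ is nonzero, and $h_{\sup}(s')\le h_{\sup}(s)+\log n$. It descends to a section of a principal line bundle on $A/G$, which is a torsion translate of a symmetric one. The map $T_v(A)\to T_v(A/G)$ is a local isometry with kernel killed by $n$, so $\ell_v(A)\le n^2\ell_v(A/G)$. Now apply the principal case to $A/G$. ∎

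**Lemma 4.3.** *If $g\ge2$ and $H$ is integral, then for $0<\eta\le1$,*
$$I\ll\eta\,\ell+\eta^{-4g-5}\mu_M(H).$$

*Proof.* Define
$$\psi_v=c\,\eta^{g+1}\ell_v\sum_{\chi\ne1}e^{-\eta\ell_v\lambda_\chi}\chi,\qquad S_v=\sum_{\chi\ne1}e^{-\eta\ell_v\lambda_\chi}|\hat\nu_v(\chi)|^2 .$$
By (3), we can choose $c=c(g)>0$ so that $\|\operatorname{Hess}\psi_v\|\le1$ and $|\psi_v|\le\ell_v$. The $\psi_v$ are real, have mean zero, and vanish for almost all $v$. Let $\bar M(t\psi)$ denote the twist at all places at once.

Let $Y=H\times H$, and let $f,\sigma:Y\to A$ be the difference and the sum. The map $f$ is surjective, because $H$ is ample and $g\ge2$. For $0\le t\le1$, put
$$\bar N_t=f^*\bar M(t\psi)+\sigma^*\bar M .$$
This is semipositive, and $\bar N_0=2(p_1^*\bar M+p_2^*\bar M)$ has ample underlying bundle.

The normalized measure of $\bar N_0$ on $Y$ is the product of the canonical measures of the factors [CL]. So its image under $\operatorname{tr}_v\circ f$ has Fourier coefficients $|\hat\nu_v(\chi)|^2$.

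Expand the top self-intersections of $\bar N_t$ and $\bar M(-t\psi)$ in powers of $t$. Each coefficient of $t^j$ with $j\ge2$ is a sum of integrals of the $\psi_v$ against signed measures of normalized total variation $O(1)$. By (A1), the essential minima therefore satisfy
$$\operatorname{ess}_Y(\bar N_t)\ge t\,c\,\eta^{g+1}\sum_vw_v\ell_vS_v-O(t^2\ell),\qquad\operatorname{ess}_A(\bar M(-t\psi))\ge-O(t^2\ell).$$

Take a generic sequence $y_i\in Y$ whose two coordinates have heights tending to $\mu_M(H)$. Then $f(y_i)$ is generic in $A$. In the sum $h_{\bar N_t}(y_i)+h_{\bar M(-t\psi)}(f(y_i))$ the two twists cancel, so its upper limit is at most $8\mu_M(H)$. Hence, for $t>0$,
$$\eta^{g+1}\sum_vw_v\ell_vS_v\ll\mu_M(H)/t+t\ell .$$

By Lemma 4.1, Cauchy–Schwarz and (3),
$$I_v\ll\ell_v\bigl(\eta+\eta^{-g/2}S_v^{1/2}\bigr)\ll\ell_v\bigl(\eta+\eta^{-g-1}S_v\bigr).$$
Sum over $v$ and take $t=\eta^{2g+3}$. ∎

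**Proposition 4.4.** *Let $g\ge2$, and let $H'\subset A$ be an ample prime divisor. Put $\Lambda=2\deg A\deg H'$. Then $h(A)\le\Lambda^{O(1)}\mu(H')$.*

*Proof.* Write $H'=H+a$ with $M=\mathcal O(H)$ symmetric. By (D4), $\Lambda^{O(1)}L-M$ is nef. So $h^0(M)\le\Lambda^{O(1)}$ and $\mu_M(H')\le\Lambda^{O(1)}\mu(H')$.

The bundle $\bar M_a=t_a^*\bar M$ is nef and has the same measures on $A$ as $\bar M$. By (A2),
$$\bar M^g\cdot H'=\bar M_a^g\cdot H=\bar M_a^g\bar M+\bar M^g\cdot H\ge\bar M^g\cdot H.$$
Thus $\mu_M(H)\le g\,\mu_M(H')$ by (A1), and it suffices to bound $\mu_M(H)$ from below.

Put $J=I+g\mu_M(H)$. By (2) and Lemmas 4.1 and 4.2,
$$\ell\le\Lambda^{O(1)}h(A),\qquad J\ge\tfrac12h_F(A)-O(\log\Lambda),\qquad J\ge(1+25\ell)^{-g}.$$
If $h(A)$ exceeds a large multiple of $\log\Lambda$, we use the second inequality. Otherwise we use the first and third. In both cases $J\ge\Lambda^{-O(1)}h(A)$.

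We can therefore choose $\eta=\Lambda^{-O(1)}$ so that the term $O(\eta\ell)$ in Lemma 4.3 is at most $J/2$. That lemma then gives $J\le\Lambda^{O(1)}\mu_M(H)$. ∎

## 5. Proof of inequality (1)

We use induction on $d=\dim X\geq1$, for all ambient dimensions at most $g$. Fix $\varepsilon>4\mu(X)$. After translating by a point of $X$ of height less than $\varepsilon/4$, we may assume that $0\in X$ and $\mu(X)<\varepsilon$. We must show that $h(A)\le\Delta^{O(1)}\varepsilon$.

Call a number *moderate* if it is at most $\Delta^{O(1)}$. Call a subvariety $Y$ of a power of $A$ *small* if $\deg Y$ and $\mu(Y)/\varepsilon$ are moderate. This includes the case where $Y$ is a point.

Products of small subvarieties are small, and so are their images under bounded homomorphisms. By Lemma 3.2, so are the components of the fibre through a general small point. We use these operations only $O(1)$ times, so all exponents stay bounded.

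Let $Z\subsetneq X$ be as in Lemma 2.1. A subvariety $X'\subset X$ not contained in $Z$ has finite stabilizer. Translating it into $\langle X'\rangle$ by one of its small points, the induction hypothesis gives:

$(\ast)$ *If $X'\subset X$ is small, $X'\not\subset Z$ and $0<\dim X'<d$, then $\deg\langle X'\rangle$ and $h(\langle X'\rangle)/\varepsilon$ are moderate.*

Write $X_j$ for the sum of $j$ copies of $X$.

### Curves

Let $d=1$. Then $g\ge2$, and $X_{g-1}$ is a small prime divisor. The tangent lines of $X$ span $\operatorname{Lie}A$. So a given nonzero vector does not lie in the span of $g-1$ general tangent lines. That span is the tangent space of $X_{g-1}$ at a general point. Hence $X_{g-1}$ has finite stabilizer, and so is ample. Proposition 4.4 finishes the proof.

From now on, $d\ge2$.

### Finding a smaller subvariety

**Lemma 5.1.** *There is a subvariety $X'$ as in $(\ast)$.*

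*Proof.* Let $k\ge2$ be minimal with $X_k=A$. Suppose that for some $j\le k$ the sum map $X\times X_{j-1}\to X_j$ is not generically finite. By (D3), its general fibres have dimension strictly between $0$ and $d$. They project injectively to $X$. So a component of the fibre through a general small point gives $X'$.

We may therefore assume that the sum map $f:Y=X^k\to A$ is generically finite.

*It suffices to find a small prime divisor $R^*\subset Y$ that meets $(X\setminus Z)^k$.* Indeed, let $R_j$ be the projection of $R^*$ to the first $j$ factors, and take $j$ minimal with $R_j\ne X^j$. Then $R_j$ is a small divisor in $X^j$ that maps onto $X^{j-1}$. A component of its fibre through a general small point is a small divisor of $X$ not contained in $Z$.

*The ramification divisor.* Choose a smooth point $x\in X\setminus Z$. The Jacobian determinant of $f$ on the smooth locus of $Y$ is not identically zero, and it vanishes at $(x,\dots,x)$. Let $R$ be the closure of a component of its zero divisor through this point.

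The degree of $R$ is moderate. To see this, take a general curve section $C$ of the normalization $\tilde Y$ by members of $|3L|$. It is smooth and lies in the smooth locus of $\tilde Y$. The pullback of a nonzero invariant $g$-form vanishes along $R$, so adjunction gives
$$R\cdot C\le K_{\tilde Y}\cdot C\le2\operatorname{genus}(C)-2\ll(\deg Y)^2 .$$

If $\dim f(R)\le g-2$, then $R$ is small by Lemma 3.3, and we take $R^*=R$.

*The fibre product.* Otherwise, near a general complex point of $R$, the map $f$ has the form
$$(z_1,\dots,z_g)\mapsto(z_1^m,z_2,\dots,z_g),\qquad m\ge2,$$
with $R=\{z_1=0\}$. The graph of $z_1\mapsto e^{2\pi i/m}z_1$ is an analytic branch of a $g$-dimensional component $Y'$ of $Y\times_AY$. This component dominates $A$, differs from the diagonal, and contains the diagonal copy $R'$ of $R$ as a divisor.

By (D1), $Y'$ has moderate degree. By Lemma 3.2, all points of $Y$ over a general torsion point of $A$ are small. The points of $Y'$ over such torsion points are dense in $Y'$. So $Y'$ is small.

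The bounded homomorphism $\delta(y_1,y_2)=y_1-y_2$ vanishes on $R'$ but not on $Y'$. There are two cases.

* If $\dim\delta(Y')\ge2$, then $R'$ is small by Lemma 3.3. We take $R^*=R$.
* If $\dim\delta(Y')=1$, take a component of the fibre of $\delta|_{Y'}$ through a general small point. It is a small divisor of $Y'$. The first projection $Y'\to Y$ is quasi-finite at that point and sends it into $(X\setminus Z)^k$. We take $R^*$ to be the image of this divisor. ∎

### Reaching all of $A$

Call a nonzero abelian subvariety $B$ *low* if $\deg B$ and $h(B)/\varepsilon$ are moderate. By Lemma 5.1 and $(\ast)$, a low subvariety exists. We show that a low $B\ne A$ lies in a strictly larger low subvariety. After at most $g$ steps, $A$ is low, which proves (1).

The degree of $A$ is moderate by (D3). Let $q:A\to B'$ be $\pi_B$ followed by the isogeny (D4) from $B$ to a principally polarized $(B',\Theta)$. Then $e_B^2L-q^*\Theta$ is nef. Let $\pi:A\to A/B$ be the quotient map. The map $(q,\pi)$ is finite. Both $q$ and $\pi$ are nonconstant on $X$, since $X$ generates $A$.

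Let $\theta$ be a nonzero section of $\Theta$. By Lemma 4.2, $h_{\sup}(\theta)\le\Delta^{O(1)}\varepsilon$. The same bound holds for the torsion translates of $\theta$, whose metrized bundles agree with $\bar\Theta$ up to torsion.

Pull back a general torsion translate to $X$. Its divisor $E$ is nonempty, and every component of $E$ is small by (A2). We can choose the translate so that $E$ contains none of any prescribed finite set of prime divisors. In particular, we may assume that no component of $E$ lies in $Z$.

We claim that $\pi$ is nonconstant on some component $X''$ of $E$.

* If $\dim\pi(X)\ge2$, only finitely many prime divisors of $X$ are contracted to points by $\pi$. We choose the translate so that none of them occurs in $E$.
* If $\dim\pi(X)=1$, every fibre of $X\to\pi(X)$ has positive dimension, and $q^*\Theta$ is ample on it. So $E$ meets every fibre.

By $(\ast)$ and (D5), $B+\langle X''\rangle$ is low. It is strictly larger than $B$. ∎

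## 6. Counting

Write $h_W$ for the absolute logarithmic Weil height. For a principally polarized $(A,\Theta)$, we use the embedding by the theta functions of $16\Theta$. In this embedding, $|h_W-16\hat h_\Theta|$ and the height of the addition formulae are $\ll h(A)$. This follows from [DP02, §3] and the comparison of the theta and Faltings heights [P].

### The degree of the exceptional set

The next lemma is a quantitative Zhang inequality of the kind introduced in [DP99].

**Lemma 6.1.** *Let $Y\subset\mathbb P^N$ be a subvariety of dimension $d\geq 1$ and degree $D$, where $N=O(1)$. Let $\Sigma\subset Y$ consist of points of height at most $T$. If every form of degree at most $2D$ vanishing on $\Sigma$ vanishes on $Y$, then the essential minimum of $h_W$ on $Y$ is $\ll T+\log2D$.*

*Proof.* Make a linear change of coordinates with integer coefficients $\ll D$ so that $Y$ misses $\{x_0=\dots=x_d=0\}$. This changes heights by $O(\log 2D)$. Put $T'=T+\log2D$.

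For $j>d$, the image of $Y$ under $(x_0:\dots:x_d:x_j)$ is a hypersurface. Its equation $F_j$ has degree $D_j\le D$ and is monic in $x_j$.

Consider the forms of degree $2D_j$ in these $d+2$ variables. Those vanishing on $\Sigma$ are exactly the multiples of $F_j$. They form a subspace $E$ of relative dimension at least $2^{-d-1}$, defined by linear equations of height $\ll D_jT'$.

The absolute Siegel lemma [DP99, Lemme 4.7] gives a nonzero element of $E$ of height at most
$$\frac{h(E)}{\dim E}+\frac12\log\dim E+1\ll D_jT',$$
where $h(E)$ is the Schmidt height. By Gelfond's inequality, $h_W(F_j)\ll D_jT'$.

Let $\zeta$ be a general $d$-tuple of roots of unity. The roots of $F_j(1,\zeta,x_j)$ have average height $\ll T'$. Each root is the $j$-th coordinate of $D/D_j$ of the $D$ points of $Y$ above $(1:\zeta)$. So one of these points has height $\ll T'$. As $\zeta$ varies, the points so obtained are Zariski dense. ∎

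**Proposition 6.2.** *There is an effective $c=c(g)>0$ with the following property. If $X$ generates $A$ and has finite stabilizer, then $\Sigma=\{x\in X:\hat h(x)\le c\,\mu(X)\}$ lies in a proper closed subset of moderate degree.*

*Proof.* Let $\iota$ be the composite of $[n]$, the isogeny (D4) and the theta embedding. Then $\iota(X)$ has degree $D\le(16n^2)^d\deg X$. If $\iota(\Sigma)$ satisfies the hypothesis of Lemma 6.1, then
$$n^2\mu(X)\ll c\,n^2\mu(X)+h(A)+\log(n\Delta).$$
For $c$ small and $n$ a large fixed power of $\Delta$, this contradicts (1). So some form of degree at most $2D$ vanishes on $\iota(\Sigma)$ but not on $\iota(X)$. Pull it back to $X$. ∎

This completes the proof of Theorem 1.

### Proof of Theorem 2

We use Rémond's Vojta inequality ([R1]; see also [R2, §3]). We need only the following consequence of its explicit constants.

> Let $A$ be principally polarized and embedded as above, and let $X\subset A$ have dimension $d$. Let $h_0\ge1$ bound the projective height of $X$, the height of the addition formulae, and $|h_W-16\hat h|$. There is $\Lambda\le\Delta^{O(1)}$ such that no points $x_0,\dots,x_d\in X\setminus Z$ satisfy
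> $$|x_0|^2\ge\Lambda h_0,\qquad|x_{i+1}|\ge\Lambda|x_i|,\qquad\langle x_i,x_{i+1}\rangle\ge(1-\Lambda^{-1})|x_i||x_{i+1}|.$$

By Zhang's inequality, we may take $h_0\ll\Delta(\mu(X)+h(A))$.

We argue by induction on $d=\dim X$. The case $d=0$ is trivial. Translating $X$ costs at most one extra dimension of $V$. So we may assume that $0\in X$, replace $A$ by $\langle X\rangle$, and replace $V$ by its orthogonal projection. Now $\deg A$ is moderate.

Suppose that $B=\operatorname{Stab}^0X\ne0$. Then $X=(X\cap B^\perp)+B$, where $X\cap B^\perp$ has moderate degree and dimension less than $d$. Orthogonal projection to $B^\perp$ does not increase distances. So the induction hypothesis for the components of $X\cap B^\perp$ gives the result.

Suppose now that the stabilizer is finite. It suffices to cover our set by $\Delta^{O(r+1)}$ proper closed subsets of $X$ of moderate degree, and then to apply the induction hypothesis to their components. For this covering statement we may assume, by (D4), that $L$ is principal. By Lemma 2.1, we may ignore the points of $Z$.

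By (1), $\inf_P\mu(X-P)\ge\Delta^{-O(1)}h(A)$. Translate $X$ so that $\mu(X)\le2\mu(X-P)$ for all $P\in A(\overline{\mathbb Q})$. We claim that
$$\hat h(P)\le\Delta^{O(1)}\mu(X-P)\qquad\text{for all }P.\tag{4}$$

The tangent spaces of $X$ at smooth points have intersection $\operatorname{Lie}\operatorname{Stab}X=0$. So $d+1$ general ones have zero intersection, and
$$f:X^{d+1}\to A^d,\qquad(x_0,\dots,x_d)\mapsto(x_1-x_0,\dots,x_d-x_0)$$
is generically finite onto its image. Choose a general tuple with $\hat h(x_i-P)\le2\mu(X-P)$ for all $i$. Its image under $f$ has height $\ll\mu(X-P)$. Lemma 3.2 then gives $\hat h(x_0)\le\Delta^{O(1)}\mu(X-P)$, and (4) follows.

Put $\rho=\mu(X)^{1/2}$, so that $\rho\ge\Delta^{-O(1)}$. For a suitable moderate $\Lambda\geq2$ we now have two statements.

**(a)** For every $P$, the set $\{x\in X:|x-P|\le(\rho+|P|)/\Lambda\}$ lies in a proper closed subset of moderate degree. This follows from (4) and Proposition 6.2 applied to $X-P$.

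**(b)** There are no $x_0,\dots,x_d\in X\setminus Z$ with $|x_0|\ge\Lambda\rho$ and $|x_{i+1}|\ge\Lambda|x_i|$ whose directions $x_i/|x_i|$ are within $1/\Lambda$ of each other. This follows from Rémond's inequality and (1).

Let $\Sigma$ be the set of $x\in X\setminus Z$ with $\operatorname{dist}(x,V)\le\rho/(10\Lambda)$. For $t\ge\rho$, put
$$\Sigma_t=\{x\in\Sigma:t-\rho\le|x|\le2\Lambda t\}.$$
By packing in $V$, the set $\Sigma_t$ splits into $\Lambda^{O(r+1)}$ parts of diameter at most $t/\Lambda$. Statement (a) applies to each part, with $P$ one of its points. So it remains to cover $\Sigma$ by $\Lambda^{O(r+1)}$ sets $\Sigma_t$.

The set $\Sigma_\rho$ contains the points with $|x|\le2\Lambda\rho$. The other points split into $\Lambda^{O(r+1)}$ classes, in each of which the directions are within $1/\Lambda$ of each other.

In a given class, the norms lie in at most $d$ intervals $[t,2\Lambda t]$. To see this, repeatedly take $t$ to be the infimum of the norms not yet covered, and pick an uncovered point of norm at most $2t$. If this could be done $d+1$ times, the chosen points would contradict (b). ∎

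### Proof of Corollary 3

We may assume that the polarization is given by a symmetric line bundle. Let $\Sigma_0\subset X\cap\Gamma$ be finite. Spread out $A,L,X,\Sigma_0$ over a $\overline{\mathbb Q}$-variety $S$.

Maximal cosets have bounded degree by Lemma 2.1, so they are parametrized by a scheme of finite type over $S$. Hence, for each subset of $\Sigma_0$, lying in a single coset contained in $X$ is a constructible condition on $S$. At a general point of $S(\overline{\mathbb Q})$, exactly the same subsets satisfy it as at the generic point. Specialization does not increase the rank. So Theorem 2 shows that $\Sigma_0$ is covered by at most $\Delta^{\kappa(r+1)}$ maximal cosets of $X$.

Each point of $X$ lies on only finitely many maximal cosets. Tychonoff's theorem therefore extends the bound from finite subsets to all of $X\cap\Gamma$. ∎

## 7. Proof of Theorem 4

The defining property of $N_0$ passes to abelian subvarieties and to isogenous varieties. In this section, divisors are effective.

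**Proposition 7.1.** *Let $(A,\Theta)$ be principally polarized, and let $\delta\ge1$ be an integer. Put $Q=2+h(A)+\log(N_0\delta)$. Let $W$ be a component of an intersection of divisors $\equiv\delta\Theta$, with $\dim W\ge1$ and finite stabilizer.*

*Then there are an integer $\delta'$ with $\delta\le\delta'\le Q^{O(1)}\delta$, and a divisor $\equiv\delta'\Theta$ that does not contain $W$ but contains*
$$\Sigma=\{x\in W:\hat h_\Theta(x)\le1/\delta'\}.$$

*Proof.* *Step 1: the parameters.* Let $Y$ be the intersection of all divisors $\equiv\delta\Theta$ that contain $W$. Then $W$ is a component of $Y$.

Suppose that $W+a\subset Y$. If $E$ is one of these divisors, then so is $E-a$. Hence $Y+a\subset Y$, and so $a\in G:=\operatorname{Stab}Y$. The group $G$ permutes the components of $Y$, and $\operatorname{Stab}W$ is finite. By (D1), $\#G\le(2\delta)^{O(1)}$.

The integer $2N_0\#G$ has $O(Q)$ prime factors. For a large constant $C=C(g)$, we can thus choose a prime $p\in[Q^C,2Q^C]$ that does not divide it. Let $D$ be the least square that is at least $p^{2g}\delta$, and put
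$$M=4\Theta,\qquad N=h^0(M)=4^g,\qquad\delta'=4p^2D,\qquad T=\lfloor(p/12)^{1/N}\rfloor .$$
In every characteristic, the fourth power of an ample bundle gives a projectively normal embedding (Koizumi, Sekiguchi). Let $H(j)$ be the Hilbert function of $W$ with respect to $M$. Let $n$ be the rank of the restriction of $H^0(A,DM)$ to $[p]W$.

*Step 2: the rank in characteristic zero.* We show that
$$n\ge\frac p6\,H(pD).\tag{5}$$
Let $\tau\in A[p]$ be nonzero. Since $-\tau\notin G$, some divisor $\equiv\delta\Theta$ contains $W+\tau$ but not $W$.

Put $k=(p-1)/2$. Take the sum of these divisors over all $\tau\ne0$, and add a general member of a base-point-free system. As $D\ge p^{2g}\delta$, we obtain a section $\sigma$ of $(p-k)pDM$ that vanishes on every $W+\tau$ with $\tau\neq0$, but not on $W$.

For $t\in H^0(A,kpDM)$, the sum of the $A[p]$-translates of $\sigma t$ has the form $[p]^*s$ with $s\in H^0(A,DM)$. On $W$ it equals $\sigma t$. Therefore $n\ge H(kpD)$.

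Nonzero finite-dimensional subspaces $U,U'$ of $\overline{\mathbb Q}(W)$ satisfy $\dim UU'\ge\dim U+\dim U'-1$. So $H(kpD)\ge k(H(pD)-1)$. Since $H(pD)\ge2$ and $k\ge p/3$, this gives (5).

*Step 3: the rank modulo $p$.* Let $v\mid p$ be a place of a sufficiently large number field, with valuation ring $O\subset K_v$ and residue field $\mathbb F$. Extend $(A,M)$ to an abelian scheme $\mathcal A$ over $O$ with a rigidified line bundle $\mathcal M$. This model induces the canonical metric.

Over $O/p$ we have $[p]=\mathrm{Ver}\circ\mathrm{Fr}$, where $\mathrm{Fr}:\mathcal A\to\mathcal A^{(p)}$ is the relative Frobenius. The bundle $\mathrm{Ver}^*\mathcal M-p\mathcal M^{(p)}$ is symmetric and is killed by $\mathrm{Fr}^*$. So it is killed by $[p]^*$, that is, by $p^2$. Being torsion, it lies in $\operatorname{Pic}^0$, where symmetric bundles are killed by $2$. Since $p$ is odd, it is trivial.

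Choose a basis $(t_i)$ of $H^0(\mathcal A,pj\mathcal M)$ in which all but the first $H(pj)$ members vanish on $W$. For $s\in H^0(\mathcal A,j\mathcal M)$, expand $\mathrm{Ver}^*s$ in the basis $(t_i^{(p)})$ and pull back by $\mathrm{Fr}$. This gives
$$[p]^*s\equiv\sum_ic_i(s)\,t_i^{\,p}\pmod p,$$
with $O$-linear maps $c_i$ to $O/p$. If $c_i(s)=0$ for all $i\le H(pj)$, then $\|s\|_v\le|p|_v$ on $[p]W$.

Let $X_1,\dots,X_N$ be a basis of $H^0(\mathcal A,\mathcal M)$. Let $\mathfrak a\subset O[X_1,\dots,X_N]$ be the homogeneous ideal of forms of norm at most $|p|_v$ on $[p]W$. Let $J$ be its image in $\mathbb F[X]$. Every submodule of $(O/p)^m$ is generated by $m$ elements, so
$$\dim(\mathbb F[X]/J)_j\le H(pj)\qquad(j\ge0).\tag{6}$$
This bound does not depend on the ramification of $O$.

*Step 4: powers of the ideal.* We argue as in the proof of Lech's inequality. Fix a monomial order. If $X^a$ has degree $D$ and is not in the initial ideal of $J^T$, then $X^{\lfloor a/T\rfloor}$ is not in the initial ideal of $J$. There are $T^N$ choices for $a \bmod T$, and each choice determines the degree of $X^{\lfloor a/T\rfloor}$. By (5) and (6),
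$$\dim(\mathbb F[X]/J^T)_D\le T^NH(pD)\le n/2 .$$
So $O[X]_D$ has a basis in which all but at most $n/2$ members lie in $\mathfrak a^T$.

Let $s_1,\dots,s_n$ be sections of $DM$, and let $y_1,\dots,y_n\in[p]W$. Scale each $s_j$ to have supremum norm $1$. By projective normality it is then the restriction of an element of $O[X]_D$. Expanding in the basis above, we obtain, for the original sections,
$$\|\det(s_j(y_i))\|_v\le p^{-Tn/2}\prod_j\sup\|s_j\|_v.\tag{7}$$

*Step 5: the product formula.* Let $\theta$ be a nonzero section of $\Theta$. The theta group acts irreducibly on $H^0(A,DM)$. So this space is spanned by the translates of $[2\sqrt D]^*\theta$ under the theta group. By Lemma 4.2, each translate has $h_{\sup}\ll h(A)$.

Suppose that every section of $DM$ vanishing on $[p]\Sigma$ vanishes on $[p]W$. Then we can choose $n$ such translates $s_j$, and $n$ points $y_i\in[p]\Sigma$, with $\det(s_j(y_i))\ne0$. Each $y_i$ has height at most $1$ with respect to $DM$.

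Apply the product formula to this determinant. Use (7) above $p$, and the trivial bound at the other places. This gives
$$\frac{Tn}2\log p\le n+\log n!+\sum_jh_{\sup}(s_j).$$
Since $n\le(4D)^g$, it follows that $T\log p\ll Q+\log p$, with an implied constant independent of $C$. This is false for large $C$.

So some section of $DM$ vanishes on $[p]\Sigma$ but not on $[p]W$. The divisor of its pullback by $[p]$ has the required properties. ∎

The next argument adapts the induction of Amoroso and Viada [AV].

**Proposition 7.2.** *Suppose that $X$ generates $A$ and lies in a divisor $\equiv L$. Put $Q=2+h(A)+\log(N_0\deg A)$. Then $\mu_L(X)\ge Q^{-O(1)}$.*

*Proof.* We use induction on $\dim A$. In dimension one the hypotheses cannot hold.

Let $\varphi$ be the isogeny (D4), of degree $m$. Choose $\varphi'$ with $\varphi\varphi'=[m]$, and replace $X$ by a component of $\varphi'^{-1}X$. We may thus assume that $L=\delta_0\Theta$ with $\Theta$ principal. This increases $Q$ by at most a bounded factor.

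For $0\le i\le g$, put $\delta_i=\lceil Q^{C}\rceil^i\delta_0$, where $C=C(g)$ is large. Let $Y_i$ be the intersection of all divisors $\equiv\delta_i\Theta$ containing $X$. Adding general translates of a theta divisor shows that $Y_{i+1}\subset Y_i$. Also $Y_0\ne A$.

*Case 1: for some $i$, a component $W\supset X$ of $Y_i$ has $B=\operatorname{Stab}^0W\neq0$.* Then $B\ne A$. Choose a subvariety $X'\subset B^\perp$ with the same image in $A/B$ as $X$. It generates $B^\perp$, and $\mu_\Theta(X')\le\mu_\Theta(X)$ by orthogonal projection.

We have $X'+B\subset W\subset E$ for some divisor $E\equiv\delta_i\Theta$. For some $b\in B$, the divisor $E-b$ does not contain $B^\perp$. Its restriction to $B^\perp$ is a divisor $\equiv\delta_i\Theta|_{B^\perp}$ that contains $X'$.

By (D1) and (D5), the parameter corresponding to $Q$ for $(B^\perp,\delta_i\Theta)$ is $\ll Q$. The induction hypothesis gives $\delta_i\,\mu_\Theta(X')\ge Q^{-O(1)}$, which proves the proposition in this case.

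*Case 2: all components of the $Y_i$ that contain $X$ have finite stabilizer.* Suppose that $\mu_\Theta(X)<1/\delta_g$. For $i<g$, apply Proposition 7.1 to each component $W\supset X$ of $Y_i$. If $C$ is large, then $\delta'\le\delta_{i+1}$. The resulting divisor contains a dense subset of $X$, hence contains $X$, but it does not contain $W$. Therefore $W\not\subset Y_{i+1}$.

So the largest dimension of a component of $Y_i$ containing $X$ drops at each of $g$ steps. This is impossible, because it starts at $g-1$ or less. Hence $\mu_L(X)\ge\delta_0/\delta_g\ge Q^{-O(1)}$. ∎

*Proof of Theorem 4.* Let $E\supset X$ be a hypersurface of degree $\omega$, and put $n=\deg A$. A component $X'$ of $[n]^{-1}X$ generates $A$ and satisfies $\mu(X')=\mu(X)/n^2$. It lies in $[n]^*E\equiv n^2E$.

By (D4), the class $(gn\omega+1)L-n^2E$ is ample, hence effective. So Proposition 7.2 applies to $X'$ with the polarization $(gn\omega+1)L$. It gives
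$$\frac{gn\omega+1}{n^2}\,\mu(X)\ \ge\ \bigl(2+h(A)+\log(N_0\,\omega\,n)\bigr)^{-O(1)},$$
which is the theorem. ∎
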